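\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\ee{\boldsymbol{e}}
\newcommand\mm{\boldsymbol{m}}
\newcommand\nn{\boldsymbol{n}}
\newcommand\dd{\boldsymbol{d}}
\newcommand\vv{\boldsymbol{v}}
\newcommand\pphi{\boldsymbol{\phi}}
\newcommand\R{\mathbb{R}}
\newcommand\Cx{\mathbb{C}}
\newcommand\sphere{\mathbb{S}^2}
\newcommand\J{\mathcal{J}}
\newcommand\NN{\mathcal{N}}
\newcommand\eps{\varepsilon}
\newcommand\ii{\mathrm{i}}
\newcommand\dr{\,\mathrm{d}r}
\newcommand\dt{\,\mathrm{d}t}
\newcommand\dy{\,\mathrm{d}y}
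\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\title[Blow-up for the inertial LLG equation]{Blow-up and its rotational instability for the Landau--Lifshitz--Gilbert equation with inertial effects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study singularities of the inertial Landau--Lifshitz--Gilbert equation (iLLG) and of the wave map equation in two space dimensions.
We prove that smooth solutions of iLLG can blow up in finite time, for all values of the material parameters, and that this blow-up has codimension one.
In an open set of equivariant data of degree one, the singular solutions form the graph of a continuous function and concentrate a harmonic map at the scale $(T-t)\exp(-(1+o(1))\sqrt{|\log(T-t)|})$.
The neighboring solutions stay smooth on a uniformly longer time interval: the harmonic map shrinks, turns by the angle $\pi$, and expands again.
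For wave maps, this gives an open set of corotational blow-up solutions with the Rapha\"el--Rodnianski rate which are all unstable under equivariant perturbations, as predicted by Merle, Rapha\"el, and Rodnianski.
For iLLG, we deduce that weak solutions with smooth data are not unique and that finite element approximations develop unbounded gradients.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Inertial dynamics and the question of blow-up}

On very short time scales, the magnetization $\mm$ of a ferromagnet behaves as if it had a mass.
This effect, predicted in~\cite{crw} and measured in~\cite{neeraj}, is modeled by the inertial Landau--Lifshitz--Gilbert equation (iLLG).
If only the exchange energy is retained, its nondimensional form is
\begin{equation}\label{eq:illg}
\partial_t\mm=-\mm\times(\Delta\mm-\alpha\,\partial_t\mm-\tau\,\partial_{tt}\mm),\qquad |\mm|=1 .
\end{equation}
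The parameters $\alpha>0$ and $\tau>0$ measure damping and inertia.
For $\tau=0$ one recovers the classical Landau--Lifshitz--Gilbert equation (LLG).

Global weak solutions of~\eqref{eq:illg} exist~\cite{ht}, and Ruggeri~\cite{ruggeri} designed two finite element schemes which converge to a weak solution along subsequences.
Error estimates, such as those in~\cite{clw}, presuppose a smooth solution.
It is therefore important to know whether smooth solutions remain smooth and whether weak solutions are unique.
In the planar computations of~\cite[Section~4.1]{ruggeri}, the discrete gradient reaches the largest value that the mesh allows, and it is left open whether this reflects a singularity of the equation.
We are not aware of any earlier proof of blow-up or of nonuniqueness for~\eqref{eq:illg}.

\subsection{Singularities of LLG and wave maps}

The principal part of~\eqref{eq:illg} is the wave map equation into the sphere.
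In the plane, wave maps blow up by concentrating a harmonic map, called a bubble.
This was proved by Krieger, Schlag, and Tataru~\cite{kst}, Rodnianski and Sterbenz~\cite{rs}, and Rapha\"el and Rodnianski~\cite{rr}; see~\cite{jeong,jlr,kim} for later developments.
In degree one, \cite{rr} provides an open set of data for which the bubble has the scale
\begin{equation}\label{eq:rr}
(T-t)\exp\big(-\sqrt{|\log(T-t)|}+O(1)\big).
\end{equation}
These works concern \emph{corotational} maps, for which the equation is scalar.
The precession in~\eqref{eq:illg} destroys this class.
Only the larger class of \emph{equivariant} maps is preserved, and there the bubble can rotate as well as shrink.

Rotation is expected to prevent blow-up for most data.
For LLG, van den Berg and Williams~\cite{vdbw} found by formal asymptotics that blow-up has codimension one and that nearby solutions quickly turn by the angle $\pi$.
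Singular solutions of LLG were constructed in~\cite{wzz,xz}.
Merle, Rapha\"el, and Rodnianski~\cite{mrr} constructed singular Schr\"odinger maps by tuning one parameter to arrest the rotation, and predicted in their comments on the main theorem that the same mechanism destabilizes the regime~\eqref{eq:rr}.
The stability of that regime without corotational symmetry is posed as a problem in~\cite[Comment~5 after Theorem~1.1]{rr}.
Jendrej, Lawrie, and Rodriguez~\cite[Section~1.2.2]{jlr} proposed to continue singular wave maps by reattaching the bubble, possibly rotated by $\pi$, in analogy with Topping's reverse bubbling~\cite{topping}.
They asked whether such continuations describe nearby regular solutions.
In the opposite direction, Krieger, Miao, and Schlag~\cite{kms} showed that some solutions of the type found in~\cite{kst}, which have limited regularity, are stable under sufficiently smooth perturbations without symmetry.

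Weak solutions are known to be nonunique in three dimensions, both for LLG~\cite{as} and for wave maps~\cite{widmayer}. These examples start from singular data.

\subsection{Contributions and outline}

We treat iLLG and wave maps together and determine the dynamics in an open set of equivariant data of degree one (Theorem~\ref{thm:main}).
The data describe a small bubble whose complex scale parameter moves slowly.
Exactly one direction of motion leads to blow-up.
For every other direction the solution stays smooth well beyond the blow-up time, however small the bubble becomes in between.
This yields the rotational instability for wave maps (Corollary~\ref{cor:wm}), as well as blow-up and nonuniqueness for the initial boundary value problem of~\cite{ruggeri} (Theorem~\ref{thm:illg}).

The proof uses no refined approximate profile.
It has three main ingredients: a local energy decay estimate modulo the zero resonance of the bubble, an invariant cone for the linearized flow, and a momentum balance which compares the speeds of the bubble at equal distances before and after a near collision.
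Several tools are borrowed.
The use of the Bogomol'nyi factorization follows~\cite{rr,rs}, and the coordinate $A$ below appears in the numerical study~\cite{ls}.
Our continuation criterion uses the $r^p$-multiplier of Dafermos and Rodnianski~\cite{dr}, and the weak-strong uniqueness argument is that of Struwe~\cite{struwe}.

Section~\ref{sec:model} describes the model, Section~\ref{sec:results} states the results, and Section~\ref{sec:proofs} contains all proofs.

\subsection{Notation}

We identify $\R^3$ with $\Cx\times\R$ and write $\ee_3=(0,1)$.
The tangent plane of $\sphere$ at $u$ is a complex line, with $\ii X:=X\times u$.
For tangent vectors we set $X\overline Y:=X\cdot Y+\ii\,X\cdot(\ii Y)\in\Cx$, and $X/Y$ is their complex ratio.
The covariant derivative $D$ along a map is the tangential part of the derivative $\partial$. It commutes with $\ii$.
We write $\|X\|_R^2=\int_0^R|X|^2r\dr$ and omit the index if $R=\infty$.
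The relations $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le CY$, and $X\simeq Y$ means $X\lesssim Y\lesssim X$.
Constants depend at most on the number called $K$ in the statement at hand.

\section{Mathematical model}\label{sec:model}

Take the cross product of~\eqref{eq:illg} with $\mm$ and use $\sqrt\tau$ as the unit of time.
The result is
\begin{equation}\label{eq:main}
D_t\partial_t\mm+\gamma\,\partial_t\mm=\Delta\mm+|\nabla\mm|^2\mm
\end{equation}
with $\gamma=(\alpha-\ii)/\sqrt\tau$.
We allow every $\gamma\in\Cx$ with $\Re\gamma\ge0$; the case $\gamma=0$ is the wave map equation.
If $\mm$ solves~\eqref{eq:main}, then $\mm(\rho t,\rho x)$ solves it with $\rho\gamma$ in place of $\gamma$.
We call this \emph{rescaling by $\rho$}.

We use the standard local theory of semilinear wave systems; see, e.g., \cite{ss}.
Smooth data on $\R^2$ which are constant and at rest outside a compact set have a unique maximal smooth solution.
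It propagates with speed at most one and depends smoothly on parameters, and its lifespan is lower semicontinuous with respect to the data.
By the usual energy estimates and the Brezis--Gallou\"et inequality~\cite{bg}, it can be continued as long as $\nabla_{t,x}\mm$ is bounded in $H^1(\R^2)$.

A map is \emph{equivariant} if $\mm(t,re^{\ii\vartheta})$ is obtained by rotating a profile $u(t,r)\in\sphere$ about $\ee_3$ by the angle $\vartheta$.
This property is preserved by~\eqref{eq:main}.
Wherever $u\neq\ee_3$, we can write
\begin{equation}\label{eq:Q}
u(t,r)=Q(r,A(t,r)),\qquad Q(r,A):=\frac{(2rA,\ |A|^2-r^2)}{|A|^2+r^2},\qquad A\in\Cx .
\end{equation}
Real $A$ corresponds to corotational maps.
For a constant $a\ne0$, the profile $Q_a:=Q(\cdot,a)$ gives a harmonic map of energy $4\pi$, with scale $|a|$ and angle $\arg a$.

On a bounded domain $\Omega$, we impose homogeneous Neumann conditions and use the notion of solution of~\cite[Definition~2.1]{ruggeri}.
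Let $\langle\cdot,\cdot\rangle$ be the product of $L^2(\Omega)$, and let $\J[\mm](t)=\frac12\int_\Omega(|\nabla\mm|^2+\tau|\partial_t\mm|^2)$.

\begin{definition}\label{def:weak}
Let $\mm^0\in H^1(\Omega;\sphere)$, and let $\vv^0\in L^2(\Omega;\R^3)$ be tangent along $\mm^0$.
A \emph{global weak solution} of~\eqref{eq:illg} is a sphere-valued map $\mm\in L^\infty(0,\infty;H^1)\cap W^{1,\infty}(0,\infty;L^2)$ with the following properties.
It attains $(\mm^0,\vv^0)$ strongly in $H^1\times L^2$ as $t\to0$. For all $\pphi\in C_c^\infty([0,\infty);H^1)$,
\[
\int_0^\infty\!\langle\partial_t\mm,\pphi\rangle\dt
=\int_0^\infty\!\big(\langle\mm\times\nabla\mm,\nabla\pphi\rangle+\langle\mm\times\partial_t\mm,\alpha\pphi-\tau\partial_t\pphi\rangle\big)\dt
-\tau\langle\mm^0\times\vv^0,\pphi(0)\rangle .
\]
Finally, $\J[\mm](t)+\alpha\int_0^t\int_\Omega|\partial_t\mm|^2\le\J[\mm](0)$ for all $t>0$.
\end{definition}

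Such solutions exist for all data on a planar polygonal domain; see~\cite{ht} and~\cite[Theorem~3.7]{ruggeri}.
The equation shows that $\mm\times\partial_t\mm$ is Lipschitz in time with values in the dual of $H^1$, with a constant controlled by the energy.
Hence $\partial_t\mm$ has a weakly continuous representative in $L^2$, which we always use.

\section{Main results}\label{sec:results}

\subsection{Blow-up has codimension one}

For $K\ge2$, let $\mathcal F_K$ be the set of pairs $(f_0,f_1)$ of radial functions in $C^\infty(\R^2;\Cx)$ which are supported in $\{|x|\le K\}$, have $C^3$-norms at most $K$, and satisfy $f_0(0)=1$ and $f_1(0)=-1$.
Given such a pair, a speed $b>0$, and an angle $s\in\R/2\pi\mathbb Z$, we prescribe
\begin{equation}\label{eq:data}
A(0,\cdot)=b\,e^{\ii s}f_0,\qquad \partial_tA(0,\cdot)=b\,f_1 .
\end{equation}
By~\eqref{eq:Q}, this defines smooth equivariant data on $\R^2$, equal to $(-\ee_3,0)$ for $|x|\ge K$.
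Let $\mm_s$ be the maximal smooth solution of~\eqref{eq:main} with these data, and let $u_s$ be its profile.

\begin{theorem}\label{thm:main}
For every $K\ge2$ there is $\bar b>0$ such that the following holds whenever $0<b\le\bar b$, $|\gamma|\le b$, $\Re\gamma\ge0$, and $(f_0,f_1)\in\mathcal F_K$.
There is a smooth function $a_s(t)\in\Cx\setminus\{0\}$ such that $|u_s(t,\cdot)-Q_{a_s(t)}|\lesssim b\sqrt{|\log b|}$ throughout the lifespan of $\mm_s$. Moreover:
\begin{itemize}
\item[\rm(i)] There is exactly one angle $s_*$ for which the lifespan is at most $K$.
It depends continuously on $(b,\gamma,f_0,f_1)$, where $\mathcal F_K$ carries the $C^\infty$-topology.
The lifespan $T$ of $\mm_{s_*}$ satisfies $|T-1|+|s_*|\lesssim|\log b|^{-1/3}$.
\item[\rm(ii)] As $t\uparrow T$, we have $\sup_{r\le T-t}|u_{s_*}(t,r)-Q_{a_{s_*}(t)}(r)|\to0$ and
\begin{equation}\label{eq:rate}
|a_{s_*}(t)|=(T-t)\exp\Big(-(1+o(1))\sqrt{|\log(T-t)|}\Big).
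\end{equation}
In particular, $\|\nabla\mm_{s_*}(t)\|_{L^\infty}\gtrsim1/|a_{s_*}(t)|\to\infty$.
\item[\rm(iii)] The neighboring solutions turn by $\pi$ and expand according to the time-reversed law:
\[
\lim_{\sigma\downarrow0}\ \limsup_{s\to s_*,\ s\ne s_*}\ \Big|\frac{a_s(T+\sigma)}{a_{s_*}(T-\sigma)}+1\Big|=0 .
\]
\end{itemize}
\end{theorem}

The condition $|\gamma|\le b$ only fixes the unit of length, so the theorem applies to all $\alpha$ and $\tau$.
The normalization in~\eqref{eq:data} at $r=0$ can always be achieved by a rotation and a rescaling, provided that $A(0,0)$ and $\partial_tA(0,0)$ are nonzero.
Thus the theorem describes an open set of smooth equivariant data, in which the data that blow up within the stated time form a continuous graph.

\begin{corollary}\label{cor:wm}
In Theorem~\ref{thm:main}, let $\gamma=0$ and let $f_0,f_1$ be real.
Then $s_*=0$.
Hence all these corotational wave maps blow up with the rate~\eqref{eq:rate}, and the data of each of them are a $C^\infty$-limit of equivariant data whose solutions are smooth on $[0,K]$.
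\end{corollary}

\subsection{Weak solutions and numerical approximations}

\begin{theorem}\label{thm:illg}
Let $\alpha,\tau>0$, let $\omega\subset\R^2$ be a bounded Lipschitz polygon, and let $\Omega$ be either $\omega$ or a film $\omega\times(0,d)$.
There are smooth data, equal to $(-\ee_3,0)$ near the lateral boundary, and a time $T>0$ with the following properties.
\begin{itemize}
\item[\rm(i)] All global weak solutions of~\eqref{eq:illg} with these data coincide on $[0,T)$ with one smooth solution $\mm$, and $\|\nabla\mm(t)\|_{L^\infty(\Omega)}\to\infty$ as $t\uparrow T$.
\item[\rm(ii)] There are at least two global weak solutions with these data.
\item[\rm(iii)] Let $\mm_{hk}$ be the approximations generated by any of the algorithms of~\cite{ruggeri}, with mesh size $h$ and time-step size $k$, under the hypotheses of~\cite[Theorem~3.7]{ruggeri}.
As $h,k\to0$, the whole family converges to $\mm$ weakly in $H^1(\Omega\times(0,T))$, and $\|\nabla\mm_{hk}\|_{L^\infty(\Omega\times(0,T))}\to\infty$.
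\end{itemize}
\end{theorem}

\begin{remark}
{\rm(i)} The experiment in~\cite[Section~4.1]{ruggeri} starts from a profile of the form~\eqref{eq:Q}, but with $A$ of size one and with zero velocity. We do not decide whether that particular solution blows up.
Theorem~\ref{thm:main} shows that a bubble can shrink below any given mesh size without blowing up.\\
{\rm(ii)} We make no claim about other blow-up regimes or about data without symmetry.
The rate~\eqref{eq:rate} agrees with~\eqref{eq:rr} to leading order in the exponent, but we have not checked that our argument covers every solution constructed in~\cite{rr}.
\end{remark}

\section{Proofs}\label{sec:proofs}

The following picture may guide the reader.
The parameter $a(t)$ moves in $\Cx$ like a particle of large mass $\log(1/|a'|)$ under the force $-|a'|^2/(2\bar a)$.
It is therefore almost free on each dyadic scale, and blow-up means that it hits the origin.
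Over many scales its speed changes by an unbounded factor, and this has to be controlled both before and after a near collision.

\subsection{The equivariant system}

We consider smooth equivariant solutions with $u(t,0)=\ee_3$ and $u=-\ee_3$ for large $r$. Set
\[
N=\ee_3-u_3u,\quad v=\partial_tu,\quad q=\partial_ru+\frac Nr,\quad L=D_r-\frac{u_3}r,\quad L^*=-D_r-\frac{1+u_3}r .
\]
For any two derivatives $\partial,\partial'$ with covariant versions $D,D'$,
\begin{equation}\label{eq:geom}
DN=-u_3\,\partial u,\qquad \partial u_3=\Re(\partial u\,\overline N),\qquad [D,D']=\ii\Im(\partial u\,\overline{\partial'u}).
\end{equation}
In particular, $LN=-u_3q$.
The right-hand side of~\eqref{eq:main} has the profile $D_r\partial_ru+\partial_ru/r+u_3N/r^2=-L^*q$.
Hence $(V,W)=(v,q)$ solves
\begin{equation}\label{eq:system}
D_tV+L^*W=F_1,\qquad D_tW-LV=F_2
\end{equation}
with $F=(F_1,F_2)=(-\gamma v,0)$. Every solution of~\eqref{eq:system} satisfies
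\begin{equation}\label{eq:density}
r\,\partial_t(|V|^2+|W|^2)=2\partial_r\big(r\Re(V\overline W)\big)+2r\Re(F_1\overline V+F_2\overline W).
\end{equation}
Let $E(t;R)=\|v\|_R^2+\|q\|_R^2$. From~\eqref{eq:density} and from $\partial_ru\cdot N=\partial_ru_3$ we obtain
\begin{equation}\label{eq:energy}
E(t';R)\le E(t;R+t'-t)\quad(t\le t'),\qquad \|\partial_ru\|^2+\|N/r\|^2=4+\|q\|^2 .
\end{equation}
We assume from now on that $E(0;\infty)\le\eps_0^2$, where $\eps_0$ is a small absolute constant.

Where $u\ne\ee_3$, let $\Xi$ be the derivative of $Q(r,\cdot)$ at $A$ in the direction $1$, and let $\Gamma=2\bar A/(r^2+|A|^2)$.
Then $\Gamma A=1+u_3$, and direct computation gives
\begin{equation}\label{eq:coord}
|\Xi|=\frac{2r}{r^2+|A|^2},\quad N=A\Xi,\quad v=A_t\Xi,\quad q=A_r\Xi,\quad D_t\Xi=-\Gamma v,\quad L\Xi=-\Gamma q .
\end{equation}

We now define the parameter $a$ at a fixed time.
Choose $r_0$ with $u_3(r_0)=0$, that is, $|A(r_0)|=r_0$.
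By~\eqref{eq:coord}, we have $|A_r|\lesssim r|q|$ where $|A|\le2r$, and $|(1/A)_r|\lesssim|q|/r$ where $|A|\ge r/2$ (with $1/A=0$ if $u=\ee_3$).
A continuity argument gives
\begin{equation}\label{eq:Aclose}
|A(r)-A(r_0)|\lesssim r\|q\|_r\quad(r\ge r_0),\qquad \Big|\frac1{A(r)}-\frac1{A(r_0)}\Big|\lesssim\frac{\|q\|_{r_0}}r\quad(r\le r_0).
\end{equation}
Fix $\varphi\in C_c^\infty(1,2)$ with integral one.
The map $\lambda\mapsto\int A(\lambda y)\varphi(y)\dy$ has derivative $O(\eps_0)$ on $[r_0/2,2r_0]$.
Hence there is a unique $a$ with modulus in this interval such that
\[
a=\int A(\lambda y)\varphi(y)\dy,\qquad\lambda:=|a| .
\]
By~\eqref{eq:Aclose}, it does not depend on the choice of $r_0$. It is smooth in time and in parameters.
Fix also a smooth cutoff $0\le\kappa\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
For a tangent field $\xi$ along $u$, define
\[
\beta[\xi]=\int\frac{\xi}{\Xi}(\lambda y)\,\varphi(y)\dy,\qquad c=\beta[v],\qquad
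\Theta=\kappa\Big(\frac r\lambda\Big)\frac Na+\Big(1-\kappa\Big(\frac r\lambda\Big)\Big)\Xi,\qquad\Lambda=\frac r{r^2+\lambda^2}.
\]
Note that $\beta[N]=a$ and $|\beta[\xi]|\lesssim\|\xi\|_{2\lambda}$. We write $Q_3$ for the third component of $Q_a$, so that $\Lambda_r=Q_3\Lambda/r$.

\begin{lemma}\label{lem:mod}
Let $R\ge2\lambda$ and $\eps=\|q\|_R$. The following estimates hold on $(0,R]$.
\begin{itemize}
\item[\rm(i)] $|u-Q_a|\lesssim\eps$, and $|A-a|\lesssim\eps r$ for $r\ge\lambda$.
\item[\rm(ii)] $|\Theta-2\Lambda\ee|\lesssim\eps/(r+\lambda)$ for a unit tangent field $\ee$ with $D_r\ee=0$.
\item[\rm(iii)] $|\xi-\beta[\xi]\Theta|\lesssim\|L\xi\|_R+\eps|\beta[\xi]|/(r+\lambda)$ for every tangent field $\xi$.
\item[\rm(iv)] If $L^*q=X+Y$, then $|q|\lesssim\|X\|_R\sqrt{\log(2+r/\lambda)}+\int_0^R|Y|\dr$.
\item[\rm(v)] If $\partial$ is a derivative in time or in a parameter, then $|\partial a-\beta[\partial u]|\lesssim\|q\|_{2\lambda}|\beta[\partial u]|$.
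\end{itemize}
\end{lemma}

\begin{proof}
Part~(i) follows from~\eqref{eq:Aclose}, and part~(v) from differentiating the definition of $a$.
Hardy's inequality, applied to $A-a$ on $r\ge\lambda$ and to $1/A-1/a$ on $r\le\lambda$, gives $\|(u-Q_a)/r\|_R\lesssim\eps$.
Since $|u_3-Q_3|\lesssim\lambda\Lambda|u-Q_a|+|u-Q_a|^2$, it follows that $\int_0^R|u_3-Q_3|\,r^{-1}\dr\lesssim\eps$.
Therefore the solution of $L\Theta_0=0$ with $\Theta_0(\lambda)=\Xi(\lambda)$ has the form $\Theta_0=2\Lambda(1+O(\eps))\ee$.
Variation of constants and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:voc}
\Big|\xi(r)-\frac\xi\Xi(\lambda)\,\Theta_0(r)\Big|\lesssim\Lambda(r)\Big|\int_\lambda^r\frac{|L\xi|}\Lambda\Big|\lesssim\|L\xi\|_R .
\end{equation}
With $\xi=N$ this yields $N/a=\Theta_0+O(\eps/\lambda)$.
For $r\ge\lambda$ we have $|L\Xi|\lesssim|N||q||\Xi|$, and $\int_0^R|N||q|\dr\lesssim\eps$ by~\eqref{eq:energy}. So $\Xi=(1+O(\eps))\Theta_0$ there.
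This proves~(ii).
Applying $\beta$ to~\eqref{eq:voc}, we find $\beta[\xi]=(1+O(\eps))(\xi/\Xi)(\lambda)+O(\lambda\|L\xi\|_R)$, and (iii) follows.
For~(iv), integrate $D_r(r|\Theta_0|q)=-r|\Theta_0|L^*q$ from $0$.
Use the Cauchy--Schwarz inequality for $X$ and the fact that $r|\Theta_0|$ is nondecreasing for $Y$.
\end{proof}

\subsection{A continuation criterion}

\begin{lemma}\label{lem:cont}
If the lifespan $T$ is finite, then $\lambda(t)\to0$ as $t\uparrow T$.
\end{lemma}

\begin{proof}
Since $|\lambda'|\lesssim\eps_0$, the limit exists. Suppose that it is positive.
Choose $\delta>0$ with $|\gamma|\delta\le\eps_0$ such that $|u-\ee_3|\lesssim\eps_0$ for $r\le\delta$ and $t\ge t_0:=T-\delta/4$.
Put $D_\pm=D_t\pm D_r$, $\mu=(\frac12+u_3)/r$, and $\psi_\pm=e^{\gamma(t-t_0)/2}\sqrt r\,(v\pm q)$.
Then
\begin{equation}\label{eq:char}
D_-\psi_+=-(\mu+\gamma/2)\psi_-,\qquad D_+\psi_-=(\mu-\gamma/2)\psi_+ .
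\end{equation}
Integration along characteristics shows that $\psi_\pm$ are bounded for $r\ge\delta/2$ and $t_0\le t<T$.

We turn to the cone $r\le\delta-(t-t_0)$. Differentiating~\eqref{eq:char} gives
\begin{align*}
D_-D_+\psi_+&=[D_-,D_+]\psi_+-(\partial_+\mu)\psi_--(\mu^2-\gamma^2/4)\psi_+,\\
D_-D_+\psi_-&=(\partial_-\mu)\psi_+-(\mu^2-\gamma^2/4)\psi_- .
\end{align*}
Here $r\mu=\frac32+O(\eps_0^2)$, $|\partial_\pm u|\lesssim|\psi_\pm|/\sqrt r+\eps_0/r$, and $|\partial_\pm u_3|\lesssim\eps_0|\partial_\pm u|$.
Write $|\psi|=|\psi_+|+|\psi_-|$. By~\eqref{eq:geom}, both pairs $(Y,k)=(\psi_++\psi_-,\frac34)$ and $(Y,k)=(\psi_+-\psi_-,\frac{15}4)$ satisfy
\[
D_-D_+Y+\frac k{r^2}Y=P,\qquad|P|\lesssim\Big(\frac{|\psi_+|^2}r+\frac{\eps_0^2}{r^2}\Big)|\psi| .
\]
Let $U=|D_+\psi_+|+|D_+\psi_-|+|\psi|/r$. By~\eqref{eq:char}, $|D_r\psi_+|\lesssim U$.
Thus, on every interval $[r_1/2,r_1]$ and with norms in $L^2(\mathrm{d}r)$ of that interval,
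\begin{equation}\label{eq:sob}
\sup|\psi_+|^2\lesssim\|\psi_+\|_{L^2}\|U\|_{L^2}.
\end{equation}
As $\|\psi\|_{L^2}\lesssim\eps_0$, we get $\|rP\|_{L^2}\lesssim\eps_0^2\|U\|_{L^2}$.
Now integrate the identity
\[
\partial_-\big(r^{1/2}|D_+Y|^2\big)+\partial_+\big(kr^{-3/2}|Y|^2\big)+\frac{|D_+Y|^2}{2r^{1/2}}+\frac{3k|Y|^2}{2r^{5/2}}=2r^{1/2}\Re(P\,\overline{D_+Y})
\]
over the cone and add the results for both $Y$.
The axis does not contribute, because $Y=O(r^{3/2})$, and the lateral flux has the favorable sign.
The right-hand side is $O(\eps_0^2)\iint r^{-1/2}U^2$ and is absorbed.
Hence $\int r^{1/2}U^2\dr$ stays bounded as $t\uparrow T$.

With constants $C$ depending on the solution, \eqref{eq:sob} now gives $|\psi_+|\le Cr^{1/4}$.
The second equation in~\eqref{eq:char} then gives $|\psi_-|\le Cr^{1/4}$.
From $|(1/A)_r|\lesssim|q|/r$ we obtain $|N|/r\le Cr^{-1/4}$.
So $|\nabla_{t,x}\mm|\le Cr^{-1/4}$ near the axis, and $\nabla_{t,x}\mm$ is bounded in $L^6(\R^2)$.
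Finally, differentiate~\eqref{eq:main} with respect to $x_j$, multiply by $\partial_j\partial_t\mm$, and use $\mm\cdot\partial_j\partial_t\mm=-\partial_j\mm\cdot\partial_t\mm$.
For $e(t)=\|\nabla_x\nabla_{t,x}\mm\|_{L^2}^2$ this gives $e'\le C(1+e+\|\nabla_{t,x}\mm\|_{L^6}^6)$.
Hence the solution extends beyond $T$, a contradiction.
\end{proof}

\subsection{Local energy decay}

In this and the next two subsections, $b$ is small in terms of $K$, and
\[
\ell=\log(1/b),\qquad\eps=b\sqrt\ell .
\]
If $\lambda\simeq b$ and $E(t;4)\lesssim\eps^2$, then Lemma~\ref{lem:mod}(ii) gives
\begin{equation}\label{eq:mass}
\|\Theta\|_\varrho^2=4\log(\varrho/b)+O(1)\qquad(2\lambda\le\varrho\le4).
\end{equation}

\begin{lemma}\label{lem:led}
There is an absolute constant $\theta\in(0,\frac13]$ with the following property.
Let $I$ be a time interval of length at most $K$ on which $b/K\le\lambda\le Kb$ and $E(t;4)\le K\eps^2$.
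Let $(V,W)$ be a smooth solution of~\eqref{eq:system} which is $O(r)$ at the axis and satisfies $\|(V,W)\|_4+\|F\|_4\le\NN$ on $I$.
Then, for $2Kb\le\varrho\le1$,
\begin{equation}\label{eq:led}
\int_I\big(\|V-\beta[V]\Theta\|_\varrho^2+\|W\|_\varrho^2\big)\dt\lesssim\ell^2\varrho^\theta\NN^2,\qquad
\int_I|\beta[V]|^2\dt\lesssim\frac{\NN^2}\ell .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to scalars.}
Choose a unit tangent field $\ee$ with $D_r\ee=0$ everywhere and $D_t\ee=0$ at $r=4$.
By~\eqref{eq:geom} and~\eqref{eq:energy}, $|D_t\ee|\le\int_r^4|v||\partial_ru|\lesssim\eps/r$.
Moreover, $|u_3-Q_3|+|\lambda'|\lesssim\eps$ and $|\Lambda_t|\le|\lambda'|\Lambda/r$.
Write $\kappa V=\Lambda f\ee$ and $\kappa W=\Lambda g\ee$, and let $G=r\Lambda^2$.
In this proof, $\|f\|_G^2=\int_0^\infty|f|^2G\dr$, and likewise for other weights. Then
\[
f_t=G^{-1}(Gg)_r+P_1,\qquad g_t=f_r+P_2,
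\]
where all functions are supported in $r\le2$, and
\[
P=P'+P'',\qquad\|P'\|_G\lesssim\NN,\qquad\|rP''\|_G\lesssim\eps\NN .
\]

\emph{Step 2: the multiplier.}
Let $x=r^2/(r^2+\lambda^2)$ and
\[
\chi=(1-x)^{\theta/2},\qquad X=r\chi\,(1+x/\theta),\qquad Y=\chi\big(\tfrac32(1-x)-\theta x-x^2\big).
\]
Using $rx_r=2x(1-x)$, $r\chi_r=-\theta x\chi$, and $rG_r=(3-4x)G$, we compute
\begin{align*}
(GX)_r-GY&=\chi G\,(1-x)\big(\tfrac52+6x/\theta\big),\\
k_1:=\frac{(GX)_r}{2G}-Y&=\chi\Big(\frac{1-x}2+\frac{3x(1-x)}\theta+\frac{\theta x+x^2}2\Big)\ge\frac38\chi,\\
k_2:=\frac G2\Big(\frac XG\Big)_r+Y&=\chi\Big(\frac{1+x}2+\frac{x^2}\theta-\frac32(\theta x+x^2)\Big)\ge\chi\Big(\frac12+\frac{x^2}{2\theta}\Big).
\end{align*}
Let $\varpi$ be the probability density on $(0,\infty)$ proportional to $(GX)_r-GY$.
With $C$ independent of $\theta$, we have $\varpi\le C\chi G(1-x)$ and $|Y_r|\le C\chi x/r$.
Let $\mathcal Sg$ be the primitive of $g$ with $\int\varpi\,\mathcal Sg\dr=0$. Then
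\begin{equation}\label{eq:hardy}
\|\mathcal Sg/r\|_{\chi G}\le C\|g\|_{\chi G},\qquad\|\mathcal Sg/r\|_G\le C\|g\|_G,\qquad\|\mathcal Sg\|_{\chi G}\le C_\theta\|rg\|_{\chi G}.
\end{equation}
Indeed, for the primitive vanishing at $r=\lambda$, these are Hardy's inequalities for power weights on $(0,\lambda)$ and on $(\lambda,\infty)$. The mean of that primitive is controlled by the bound on $\varpi$.

Set $Z=\mathcal Sg$, $\zeta=\int\varpi f\dr$, and
\[
\mathcal Y=-\Re\int_0^\infty G\bar f\,(Xg+YZ)\dr .
\]
We have $Z_t=f-\zeta+\mathcal SP_2+(\partial_t\mathcal S)g$.
Let $\mathcal R$ collect the terms of $\mathcal Y'$ which contain $P$ or $\lambda'$.
Integration by parts gives
\[
\mathcal Y'=\int\Big(\tfrac12(GX)_r|f|^2-GY\Re\big(\bar f(f-\zeta)\big)+Gk_2|g|^2+GY_r\Re(\bar gZ)\Big)\dr+\mathcal R .
\]
Since $\int(GX)_r\dr=0$ and $\int\varpi(f-\zeta)\dr=0$, the first two terms integrate to $\int Gk_1|f-\zeta|^2\dr$.
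Moreover,
\[
|Y_rgZ|\le\chi\Big(\frac{x^2}{2\theta}|g|^2+\frac{C^2\theta}2\,\frac{|Z|^2}{r^2}\Big).
\]
By the first inequality in~\eqref{eq:hardy}, we can fix $\theta$ so small that
\[
\mathcal Y'\ge\tfrac14\big(\|f-\zeta\|_{\chi G}^2+\|g\|_{\chi G}^2\big)+\mathcal R .
\]

\emph{Step 3: the errors.}
We have $X+r|Y|\lesssim r\chi\lesssim b^\theta$ for $r\le2$.
By the second inequality in~\eqref{eq:hardy}, $|\mathcal Y|\lesssim b^\theta\NN^2$.
For the same reason, the terms in which $P$ appears without $\mathcal S$, and the term with $\mathcal SP_2'$, are $O((b^\theta+\eps)\NN^2)$.
The term with $\mathcal SP_2''$ is $O(\eps\NN^2)$ by the third inequality in~\eqref{eq:hardy}.
The time derivatives of $G,X,Y$ contribute $O(|\lambda'/\lambda|\,b^\theta\NN^2)=O(\sqrt\ell\,b^\theta\NN^2)$.
Finally, $(\partial_t\mathcal S)g=-\int\varpi_tZ\dr$ is a constant of size $O(|\lambda'|\,\|Z/r\|_G)$, so it contributes $O(\eps\NN^2)$.

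We integrate over $I$ and use $\chi\gtrsim(b/\varrho)^\theta$ for $r\le\varrho$. This gives
\[
\int_I\big(\|V-\zeta\Lambda\ee\|_\varrho^2+\|W\|_\varrho^2\big)\dt\lesssim\sqrt\ell\,\varrho^\theta\NN^2 .
\]
As $|\zeta|\lesssim\NN$, Lemma~\ref{lem:mod}(ii) gives $\zeta\Lambda\ee=\tilde\zeta\Theta+O(\eps\NN/(r+b))$ for some $\tilde\zeta(t)$.
Since $\beta[\Theta]=1+O(\eps)$, we have $|\beta[V]-\tilde\zeta|\lesssim\|V-\zeta\Lambda\ee\|_{2\lambda}+\eps\NN$.
With~\eqref{eq:mass}, the first estimate in~\eqref{eq:led} follows.
The second follows from the first with $\varrho=\sqrt b$, because $\|\Theta\|_\varrho^2\simeq\ell$.
\end{proof}

\subsection{The linearized flow on one scale}

Let $u$ depend smoothly on a parameter $s$.
A \emph{variation} is a field $\xi=\partial u$, where $\partial$ is a linear combination of $\partial_s$ and $\partial_t$ with constant real coefficients.
With $\nu=c/a$, we define
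\begin{equation}\label{eq:VW}
V=D_t\xi+(1+u_3)\nu\xi,\qquad W=L\xi,\qquad H[\xi](t;R)=\|V\|_R^2+\|W\|_R^2 .
\end{equation}
Differentiating the equation $D_tv+\gamma v+L^*q=0$ and using~\eqref{eq:geom}, we obtain
\[
D_t^2\xi+\gamma D_t\xi+L^*W=\frac{N\bar\xi}r\,q+\ii\Im(\xi\bar q)q-\ii\Im(\xi\bar v)v,\qquad[D_t,L]=\ii\Im(v\bar q)-\frac{v\overline N}r .
\]
Hence $(V,W)$ solves~\eqref{eq:system} with
\begin{equation}\label{eq:F}
\begin{aligned}
F_1&=\big((1+u_3)\nu-\gamma\big)D_t\xi+\partial_t\big((1+u_3)\nu\big)\xi+\frac{N\bar\xi}r\,q+\ii\Im(\xi\bar q)q-\ii\Im(\xi\bar v)v,\\
F_2&=-(1+u_3)\nu W+\Big(\ii\Im(v\bar q)-\frac{(v-\nu N)\overline N}r-\nu\Re(q\overline N)\Big)\xi .
\end{aligned}
\end{equation}
The purpose of the correction in $V$ is that $F_2$ contains $v-\nu N$, which near the bubble is much smaller than $v$.

\begin{proposition}\label{prop:step}
Suppose that $\lambda(0)=|c(0)|=b$, $|\gamma|\le Kb$, and $H[v](0;20)\le Kb^2$.
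Then the solution exists on $[0,\frac23]$.
Write $H[\xi](t)=H[\xi](t;20-t)$.
For $0\le t\le\frac23$ and $r\le20-t$, we have $\lambda\simeq b$, $E(t;20-t)\simeq\ell b^2$, and
\begin{equation}\label{eq:static}
|v-c\Theta|\lesssim\sqrt{H[v]}+\frac{b\eps}{r+b},\qquad|q|\lesssim b+\sqrt{\ell H[v]} .
\end{equation}
For every variation $\xi=\partial u$, with $\NN(t)^2=|\beta[\xi](t)|^2+H[\xi](t)$, we have
\begin{gather}
|\beta[\xi](t)-\beta[\xi](0)|\lesssim\ell^{-1/2}\NN(0),\qquad H[\xi](t)\le H[\xi](0)+C\ell^{-1/2}\NN(0)^2,\label{eq:lin}\\
|\partial c|\lesssim\sqrt{H[\xi]}+b\,|\beta[\xi]| .\label{eq:dc}
\end{gather}
\end{proposition}

\begin{proof}
We work on the maximal subinterval of $[0,\frac23]$ on which the solution exists, $|c-c(0)|\le b/10$, and $H[v]\le(K+1)b^2$.
There $|a'|\le1.2\,b$, so $b/5\le\lambda\le2b$ and $|\nu|\simeq1$.
It suffices to prove the estimates on this subinterval. Then~\eqref{eq:lin} for $\xi=v$ and Lemma~\ref{lem:cont} show that it is all of $[0,\frac23]$.
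In this proof, norms without an index are taken over $r\le20-t$.

\emph{Step 1: pointwise bounds.}
Let $w=b/(r+b)$, so that $b\lesssim w\le1$.
Lemma~\ref{lem:mod}(iii) gives $|\xi|\lesssim\NN w/b$, and in particular $|v|\lesssim w$.
If $V$ is formed with $\xi=v$, then
\begin{equation}\label{eq:Lq}
L^*q=-V+\big((1+u_3)\nu-\gamma\big)v .
\end{equation}
For $r\ge\lambda$ we have $1+u_3\lesssim|N|^2$. By~\eqref{eq:energy}, the last term is therefore $O(b)$ in $L^1(\mathrm{d}r)$.
Lemma~\ref{lem:mod}(iv) yields $|q|\lesssim b+\sqrt{H[v]\log(2+r/\lambda)}$.
Thus $\|q\|\lesssim\eps$. Now~\eqref{eq:static} and $E\simeq\ell b^2$ follow from Lemma~\ref{lem:mod}(iii) and~\eqref{eq:mass}.

The same bound on $q$ shows that $|q(r)|+\|q\|_{\max(r,2\lambda)}\lesssim bw^{-1/4}$.
We apply Lemma~\ref{lem:mod} with $R=\max(r,2\lambda)$ and note that $\beta[v-\nu N]=0$ and $L(v-\nu N)=Lv+\nu u_3q$. This gives
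\begin{equation}\label{eq:pointwise}
|q|+|v-\nu N|\lesssim bw^{-1/4},\qquad|N|\le|u+\ee_3|\lesssim w^{3/4},\qquad1+u_3\lesssim w^{3/2}.
\end{equation}

\emph{Step 2: the parameters.}
On $[\lambda,2\lambda]$ let $B=\partial A=\xi/\Xi$, so that $|B|\lesssim\NN$. By~\eqref{eq:coord},
\[
V=B_t\Xi-\Gamma B(v-\nu N),\qquad W=B_r\Xi-\Gamma Bq .
\]
Hence the means of $|B_t|$ and $|B_r|$ over $[\lambda,2\lambda]$ are $O(\|V\|_{2\lambda}+b\NN)$ and $O(\NN)$, respectively.
For $\xi=v$, the latter shows that the mean of $|A_{tr}|$ is $O(b)$.
With the integrands evaluated at $r=\lambda y$, we have $\partial_t\beta[\xi]=\int(B_t+y\lambda'B_r)\varphi\dy$ and $\partial c=\int(B_t+y\,\partial\lambda\,A_{tr})\varphi\dy$. Therefore
\begin{equation}\label{eq:dbeta}
|\partial_t\beta[\xi]|+|\partial c|\lesssim\|V\|_{2\lambda}+b\NN .
\end{equation}
This proves~\eqref{eq:dc}. For $\xi=v$ it gives $|c'|\lesssim b$, and so $|\nu'|\lesssim1$.

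\emph{Step 3: the energy estimate.}
Inserting these bounds in~\eqref{eq:F}, we find
\[
|F|\lesssim w(|V|+|W|)+\big(w^{3/2}+bw^{-1/4}|N|/r\big)|\xi| .
\]
Since $\|w^2\|\lesssim b$ and $\|N/r\|\lesssim1$, this implies $\|w^{-1/2}F\|\lesssim\NN$. By~\eqref{eq:density},
\begin{equation}\label{eq:dH}
\frac{\mathrm d}{\mathrm dt}H[\xi]\le C\NN\,\|w^{1/2}(V,W)\| .
\end{equation}
By~\eqref{eq:dbeta}, \eqref{eq:dH}, and Gronwall's lemma, $\NN(t)\lesssim\NN(0)$.
Now apply Lemma~\ref{lem:led} with $\varrho=\sqrt b$.
As $\|w^{1/2}\Theta\|\lesssim1$, and $w\le\sqrt b$ for $r\ge\varrho$, we get
\[
\int\|w^{1/2}(V,W)\|^2\dt\lesssim\NN(0)^2/\ell .
\]
Inserting this in~\eqref{eq:dbeta} and~\eqref{eq:dH} proves~\eqref{eq:lin}.
\end{proof}

\subsection{Momentum balance}

When the bubble expands, we have no useful bound on $H[v]$, and we rely on the energy alone.
For $R\ge2\lambda$, define the momentum and the force by
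\[
M(t;R)=\frac14\int\kappa\Big(\frac rR\Big)\,v\overline\Theta\;r\dr,\qquad
\Phi(t;R)=\frac14\int\kappa\Big(\frac rR\Big)\big(v\,\overline{D_t\Theta}-q\,\overline{L\Theta}\big)r\dr .
\]
The equation for $v$ and an integration by parts give
\begin{equation}\label{eq:balance}
\partial_tM=\Phi-\gamma M+O\big(R^{-1}\sqrt{E(t;2R)}\big).
\end{equation}

\begin{lemma}\label{lem:flight}
Let $|\gamma|\le Kb$. Let $I$ be an interval of length at most $K$ on which $b/K\le\lambda\le Kb$ and $E(t;R)\le K\eps^2\sqrt R$ for all $R\ge1$.
Let $p=M(t_0;1)/\ell$ for some $t_0\in I$. Then, for all $R\ge1$,
\begin{gather}
\int_I\Big|\Phi(t;R)+\frac{|c|^2}{2\bar a}\Big|\dt\lesssim\frac b\ell,\label{eq:force}\\
\|c-p\|_{L^2(I)}+\|a'-p\|_{L^2(I)}+\sup_{t\in I}\Big|\frac{M(t;1)}\ell-p\Big|\lesssim\ell^{-1/3}b .\label{eq:flight}
\end{gather}
\end{lemma}

\begin{proof}
Let $\varrho=\sqrt b$.
For $r\ge\varrho$, the bracket in $\Phi$ equals $-\overline\Gamma(|v|^2-|q|^2)$, and $|\Gamma|\lesssim b/r^2+\|q\|_r/r\lesssim\min(1,r^{-3/4})$.
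By a dyadic summation, this region contributes $O(\eps^2)$.

For $r\le\varrho$, let $\Gamma_0=(1+Q_3)/a=2\bar a/(r^2+\lambda^2)$.
By Lemma~\ref{lem:mod}, the quantities $\Gamma-\Gamma_0$ (for $r\ge\lambda$), $(1+u_3)/a-\Gamma_0$, and $N/a-\Xi$ (for $\lambda\le r\le2\lambda$) are $O(\eps/b)$.
Also $|c|\lesssim\eps$ and $|a'-c|\lesssim\eps^2$.
Using~\eqref{eq:coord} and
\[
D_t\frac Na=-\frac{1+u_3}a\,v+\frac1a\Big(v-\frac{a'}aN\Big),
\]
we obtain
\[
\|L\Theta\|_\varrho\lesssim\eps/b,\qquad\|D_t\Theta+\Gamma_0v\|_\varrho\lesssim\big(\|v-c\Theta\|_\varrho+\eps^2\big)/b .
\]
Consequently,
\[
\Phi=-\frac14\int_0^\varrho\overline{\Gamma_0}\,|v|^2r\dr+O\Big(\frac\eps b\big(\|v-c\Theta\|_\varrho+\|q\|_\varrho+\eps^2\big)\Big).
\]
By Lemma~\ref{lem:mod}(ii), replacing $|v|^2$ by $4|c|^2\Lambda^2$ and then $\varrho$ by $\infty$ in the integral causes an error of the same size.
Moreover, $\int_0^\infty\overline{\Gamma_0}\Lambda^2r\dr=1/(2\bar a)$.
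Lemma~\ref{lem:led} applies to $(v,q)$ with $\NN\simeq\eps$.
It shows that the time integral of the error is $O(\ell^2b^{1+\theta/4})$, which proves~\eqref{eq:force}.
It also shows that $\|c\|_{L^2(I)}\lesssim b$.
By~\eqref{eq:balance}, $M(\cdot\,;1)$ therefore varies by $O(\eps)$ on $I$.

Next take $\varrho=\ell^{-4/\theta}$ and split the integral defining $M$ at $\varrho$. By~\eqref{eq:mass},
\[
|M(t;1)-\ell c|\lesssim\sqrt\ell\,\|v-c\Theta\|_\varrho+|c|\log\ell+\eps\sqrt{\log\ell}.
\]
By Lemma~\ref{lem:led}, the right-hand side is $O(\ell^{2/3}b)$ in $L^2(I)$. This proves~\eqref{eq:flight}.
\end{proof}

\subsection{The collapse}\label{sec:collapse}

We begin the proof of Theorem~\ref{thm:main}. From now on, $b$ is the number in~\eqref{eq:data}, and $a_s(t)$ is the parameter $a$ of $u_s(t,\cdot)$.

\subsubsection{The initial data}
At $t=0$ we have $r+|A|\simeq r+b$.
With $w=b/(r+b)$, it follows that $|\Xi|\lesssim w/b$, $|\Gamma|\lesssim w^2/b$, and $1+u_3\lesssim w^2$.
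Since $f_0,f_1$ are radial, $|A_r|+|A_{tr}|+|A_{rr}-A_r/r|\lesssim br$.
Hence $|v|\lesssim w$, $|q|\lesssim b$, and $E(0;\infty)\lesssim b^2|\log b|$.
With~\eqref{eq:energy} and Lemma~\ref{lem:mod}(i), this proves the bound on $u_s-Q_{a_s}$ in the theorem.

Further, $a(0)=be^{\ii s}(1+O(b^2))$, $c(0)=-b(1+O(b^2))$, and $\lambda(0)$ does not depend on $s$. By~\eqref{eq:coord},
\begin{gather*}
Lv=A_{tr}\Xi-\Gamma A_tq,\qquad D_tv=(A_{rr}-A_r/r)\Xi-\Gamma A_rq+2(1+u_3)q/r-\gamma v,\\
\partial_su=\ii N,\qquad L\partial_su=-\ii u_3q,\qquad D_t\partial_su=-\ii(1+u_3)v .
\end{gather*}
So the fields~\eqref{eq:VW} are $O(b+w^3)$ for both $\xi=v$ and $\xi=\partial_su$, and
\begin{equation}\label{eq:initial}
H[v](0;30)+H[\partial_su](0;30)\lesssim b^2,\qquad\beta[\partial_su](0)=\ii a(0).
\end{equation}

\subsubsection{Iteration over scales}
We define times $0=t_0<t_1<\cdots$, depending on $s$, as follows. Given $t_j$, let
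\begin{gather*}
c_j=c(t_j),\qquad b_j=|c_j|,\qquad\ell_j=\log(1/b_j),\qquad\eta_j=\ell_j^{-1/3},\\
z_j=-a(t_j)/c_j,\qquad\rho_j=|z_j|,\qquad\varsigma_j=\Im z_j/\rho_j,\\
E_j=E(t_j;20\rho_j),\qquad C_j[\xi]=\rho_j^2\,H[\xi](t_j;20\rho_j)\big/|\beta[\xi](t_j)|^2 .
\end{gather*}
Thus $z_0=e^{\ii s}(1+O(b^2))$.
We call the index $j$ \emph{aimed} if $\Re z_j>0$ and $|\varsigma_j|\le\frac1{10}$.
If $j$ is aimed, $t_{j+1}$ is the first later time at which $\lambda=\lambda(t_j)/2$. Otherwise we stop.

By~\eqref{eq:initial}, $C_0[v]\le K_1$ for a constant $K_1\ge2$ depending only on $K$.
If $0$ is aimed, then $\ii a(0)$ and $c(0)$ are almost orthogonal. For $\xi=k_1\partial_su+k_2v\ne0$ we then have, after enlarging $K_1$,
\begin{equation}\label{eq:cone0}
|\beta[\xi](0)|\ge\tfrac12b\sqrt{k_1^2+k_2^2},\qquad C_0[\xi]\le K_1 .
\end{equation}

Suppose that $C_j[v]\le K_1$, that $|\gamma|\rho_j\le K_1b_j$, and that $b_j$ is small.
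After rescaling by $\rho_j$, Proposition~\ref{prop:step} applies at time $t_j$ with $b_j$ in place of $b$.
Together with~\eqref{eq:mass}, it gives
\begin{equation}\label{eq:Mj}
E_j\simeq\ell_jb_j^2,\qquad M(t_j;\rho_j)=\ell_jc_j+O(b_j).
\end{equation}
On $[t_j,t_j+\frac23\rho_j]$, both $c$ and $a'$ equal $c_j(1+O(\eta_j))$, and so
\begin{equation}\label{eq:line}
a(t)=c_j\big(t-t_j-z_j+O(\eta_j\rho_j)\big).
\end{equation}
If $j$ is aimed, then $\lambda'<0$ on this interval. Hence $t_{j+1}$ exists and is smooth in $s$, and
\begin{equation}\label{eq:rec}
\begin{gathered}
0.49\rho_j\le t_{j+1}-t_j\le0.52\rho_j,\qquad z_{j+1}=z_j-(t_{j+1}-t_j)+O(\eta_j\rho_j),\qquad\Re z_{j+1}>0,\\
c_{j+1}=(1+O(\eta_j))c_j,\qquad\rho_{j+1}=(\tfrac12+O(\eta_j))\rho_j,\qquad\varsigma_{j+1}=2\varsigma_j+O(\eta_j).
\end{gathered}
\end{equation}
By~\eqref{eq:lin}, every variation with $C_j[\xi]\le K_1$ satisfies
\begin{equation}\label{eq:cone}
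C_{j+1}[\xi]\le\tfrac13C_j[\xi]+C\eta_j\le K_1,\qquad|\beta[\xi](t_{j+1})|\ge0.9\,|\beta[\xi](t_j)| .
\end{equation}
Moreover, $\rho_j/b_j$ decreases, and~\eqref{eq:energy} gives $E_{j+1}\le E(t_j;12\rho_j)\le E_j$.
By~\eqref{eq:Mj}, it follows that $b_i\lesssim b_j$ and $\eta_i\lesssim\eta_j$ for $i\ge j$.
In particular, the three assumptions made above hold at every step, including the one at which we stop.

By~\eqref{eq:cone}, there is $j_0\ge1$, depending only on $K$, such that all $C_j[\xi]$ with $j\ge j_0$ are as small as we need, provided that $\bar b$ is small.
We claim that
\begin{equation}\label{eq:sum}
\sum_{i\ge j}b_i\lesssim\ell_jb_j .
\end{equation}
Indeed, for an aimed index $i\ge j_0$, \eqref{eq:static} gives $|v(t_i,r)|\ge b_i/r$ on $[12\rho_i,20\rho_i]$. Hence $E_i-E_{i+1}\gtrsim b_i^2$.
The function $\Psi(E)=\sqrt{E|\log E|}$ has derivative $\simeq1/b_i$ on $[E_{i+1},E_i]$.
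So $b_i\lesssim\Psi(E_i)-\Psi(E_{i+1})$, and~\eqref{eq:sum} follows by summation, as at most $j_0+1$ terms are left over.

\subsubsection{The exceptional angle}
Let $S_j$ be the set of $s$ for which $0,\dots,j$ are aimed.
Fix $j\ge j_0$ and $s\in S_{j-1}$. Let $\partial=\partial_s+t_j'(s)\partial_t$, with the coefficient frozen, and let $\xi=\partial u$.
Since $\lambda(t_j)=2^{-j}\lambda(0)$ does not depend on $s$, the number $\partial a/a$ is purely imaginary at $t_j$.
By Lemma~\ref{lem:mod}(v), its modulus is close to $|\beta[\xi]|/\lambda$.
By~\eqref{eq:dc}, $|\partial c/c|\lesssim(C_j[\xi]^{1/2}+b_j)|\beta[\xi]|/\lambda$.
Thus~\eqref{eq:cone0} and~\eqref{eq:cone} give
\begin{equation}\label{eq:expand}
\Big|\frac{\mathrm d}{\mathrm ds}\arg z_j\Big|=\Big|\Im\Big(\frac{\partial a}a-\frac{\partial c}c\Big)\Big|\ge\frac{|\beta[\xi](t_j)|}{2\lambda(t_j)}\ge\frac{1.8^j}5 .
\end{equation}
For $j\le j_0$ we have $\varsigma_j=2^j\sin s+O(\eta_0)$. Hence the interval around $0$ on which $|\sin s|\le0.15\cdot2^{-j_0}$ lies in $S_{j_0-1}$ and contains $S_{j_0}$.
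By~\eqref{eq:expand}, $S_{j_0}$ is a compact interval which $\varsigma_{j_0}$ maps monotonically onto $[-\frac1{10},\frac1{10}]$.
By~\eqref{eq:rec}, \eqref{eq:expand}, and induction, the same holds for all $j\ge j_0$, and $|S_j|\lesssim1.8^{-j}$.
Therefore exactly one angle $s_*$ belongs to all $S_j$.

Let $s=s_*$. By~\eqref{eq:rec}, the times $t_j$ increase to a finite limit $T$, and
\begin{equation}\label{eq:T}
T-t_j=z_j+O(\eta_j\rho_j).
\end{equation}
As $\lambda(t_j)\to0$, $T$ is the lifespan.
From~\eqref{eq:T} we obtain $\varsigma_j=O(\eta_j)$ and $|T-1|+|s_*|\lesssim\eta_0$.

\subsubsection{The rate}
Still let $s=s_*$. By~\eqref{eq:sum} we have $b_j\to0$, and then $C_j[v]\to0$ by~\eqref{eq:cone}.
Since $E_j\to0$, Lemma~\ref{lem:mod}(i) gives the convergence of the profile in part~(ii) of the theorem.

Shift $t_j$ to $0$, rescale by $\rho_j$, and consider the rectangle $0\le t\le\frac23$, $\frac14\le r\le2$.
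With $V,W$ formed from $\xi=v$, we have $D_tq=W$ there, and $D_rq=V+O(b_j^2)$ by~\eqref{eq:Lq} and~\eqref{eq:pointwise}.
Since $H[v]=o(b_j^2)$ by~\eqref{eq:lin}, the oscillation of $|q|$ on the rectangle is $o(b_j)$.
In the original variables, the numbers $q_j=\rho_j|q(t_j,\rho_j)|/b_j$ thus satisfy $q_{j+1}\le0.6q_j+o(1)$, and so they tend to zero.
Hence $q=o(b_j)$ on the rescaled rectangle. By~\eqref{eq:static}, also $|v|=(2+o(1))b_j/r$ there.

Let $e_j=E(t_j;\rho_j)$. By~\eqref{eq:static} and~\eqref{eq:mass}, $e_j=(4+o(1))\ell_jb_j^2$.
By~\eqref{eq:density} and the bounds just proved, $E(t_{j+1};\rho_j)=e_j+o(b_j^2)$.
Removing the annulus $\rho_{j+1}\le r\le\rho_j$ gives
\[
e_{j+1}=e_j-(4\log2+o(1))b_j^2=e_j\Big(1-\frac{\log2+o(1)}{\ell_j}\Big).
\]
Since $|\log e_j|=(2+o(1))\ell_j$, it follows that $|\log e_{j+1}|^2-|\log e_j|^2\to4\log2$.
Therefore $\ell_j^2=(1+o(1))\,j\log2=(1+o(1))|\log\rho_j|$.
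On $[t_j,t_{j+1}]$ we have $T-t\simeq\rho_j$ and $\lambda\simeq\rho_je^{-\ell_j}$. This proves~\eqref{eq:rate}.

\subsection{The near collision}

Let $s\ne s_*$, and let $J\ge0$ be the first index which is not aimed.
For $t\ge t_J$, put $z^+(t)=t-t_J-z_J$. As $J$ is not aimed,
\begin{equation}\label{eq:miss}
\tfrac1{20}(t-t_J+\rho_J)\le|z^+(t)|\le t-t_J+\rho_J .
\end{equation}
We pair each interval of the collapse with a later interval of about the same length:
\[
t_j^+=t_J+\rho_j-\rho_J\quad(j\le J),\qquad I_j^-=[t_j,t_{j+1}],\qquad I_j^+=[t_{j+1}^+,t_j^+]\quad(j<J).
\]
The intervals $[t_j,t_j^+]$ are nested, and $t_j^+-t_j\le3\rho_j$.
So on $[t_j,t_j^+]$, as long as the solution exists, \eqref{eq:energy} gives $E(t;17\rho_i)\le E_i$ for all $i\le j$.
We also have $E(t;\infty)\lesssim E_0$, and $E_i\lesssim\ell_jb_j^2\sqrt{\rho_i/\rho_j}$ by~\eqref{eq:rec}. Hence
\begin{equation}\label{eq:envelope}
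E(t;R\rho_j)\lesssim\ell_jb_j^2\sqrt R\qquad(R\ge1,\ t_j\le t\le t_j^+).
\end{equation}
This is the energy bound required by Lemma~\ref{lem:flight} after rescaling by $\rho_j$.

\begin{proposition}\label{prop:miss}
The solution exists on $[0,K]$.
For $0\le j<J$, it also exists on $I_j^+$ and satisfies $a(t)=c_jz^+(t)(1+O(\eta_j))$ there.
\end{proposition}

\begin{proof}
Define
\[
p_j=\frac{M(t_j^+;\rho_j)}{\ell_j},\qquad d_j=\frac{|a(t_j^+)-p_jz^+(t_j^+)|}{b_j\rho_j}.
\]
We show for $j=J,J-1,\dots,0$ that the solution exists up to $t_j^+$ and that
\begin{equation}\label{eq:claim}
d_j+|p_j-c_j|/b_j\lesssim\eta_j .
\end{equation}
For $j=J$ this follows from~\eqref{eq:Mj}. Let $j<J$.
About the larger indices we assume only that the left-hand side of~\eqref{eq:claim} is at most $10^{-3}$. Thus the constants below do not accumulate.

\emph{Step 1: crossing $I_j^+$.}
As long as $|a-p_{j+1}z^+|\le10^{-2}b_j\rho_j$ on $I_j^+$, \eqref{eq:miss} gives $\lambda\simeq b_j\rho_j$.
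Then Lemma~\ref{lem:flight} applies after rescaling by $\rho_j$.
Changing the cutoff radius in $M$ from $\rho_{j+1}$ to $\rho_j$ costs $O(\sqrt{\ell_j}\,b_j)$, and $\ell_{j+1}=\ell_j+O(1)$.
Hence~\eqref{eq:flight} holds with $p=p_{j+1}$. Integrating $a'$, we obtain
\begin{equation}\label{eq:cross}
|a(t)-p_{j+1}z^+(t)|\le(0.6\,d_{j+1}+C\eta_j)\,b_j\rho_j .
\end{equation}
By continuity and Lemma~\ref{lem:cont}, the solution exists and satisfies~\eqref{eq:cross} on all of $I_j^+$.
By~\eqref{eq:flight}, $p_j=p_{j+1}+O(\eta_jb_j)$.
So $d_j\le0.6\,d_{j+1}+C\eta_j$. The same inequality holds for the larger indices, and thus $d_j\lesssim\eta_j$.

\emph{Step 2: the force on each interval.}
Let $j\le i<J$. By~\eqref{eq:rec}, $|\varsigma_i|+\rho_J/\rho_i\lesssim\delta_i:=\eta_i+0.6^{J-i}$.
On $I_i^-$ we have $|c|^2=c_i\overline{a'}(1+O(\eta_i))$. Also, $\log a$ changes there by $-\log2+O(\delta_i)$, because of~\eqref{eq:line}.
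On $I_i^+$ we have $a=p_i(t-t_J+\rho_J)(1+O(\delta_i))$ and $|a|\simeq b_i\rho_i$, and $t-t_J+\rho_J$ runs from $\rho_{i+1}$ to $\rho_i$.
By~\eqref{eq:flight}, $c=p_i+O(\eta_ib_i)$ there in the quadratic mean.
Thus~\eqref{eq:force}, rescaled by $\rho_i$ and with $R=\rho_j/\rho_i$, gives
\[
\int_{I_i^-}\Phi(t;\rho_j)\dt=\frac{\log2}2\,c_i+O(\delta_ib_i),\qquad
\int_{I_i^+}\Phi(t;\rho_j)\dt=-\frac{\log2}2\,p_i+O(\delta_ib_i).
\]
By~\eqref{eq:sum}, the errors add up to $O(\eta_j\ell_jb_j)$.

\emph{Step 3: the balance across the collision.}
We integrate~\eqref{eq:balance} over $[t_j,t_j^+]$ with the fixed radius $R=\rho_j$.
By~\eqref{eq:envelope}, the last term contributes $O(\sqrt{\ell_j}\,b_j)$.
On $I_i^\pm$ we have $\lambda\simeq2^{j-i}b_j\rho_j$, and hence $|M|\lesssim b_j\sqrt{\ell_j(\ell_j+i-j)}$.
So the damping contributes $O(|\gamma|\rho_j\ell_jb_j)=O(\ell_jb_j^2)$.
Let $\Sigma_j=\sum_{i=j}^{J-1}(p_i-c_i)$ and $\Sigma_J=0$. With~\eqref{eq:Mj} and Step~2, we arrive at
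\begin{equation}\label{eq:key}
\ell_j(p_j-c_j)=-\frac{\log2}2\,\Sigma_j+O(\eta_j\ell_jb_j).
\end{equation}
Since $p_j-c_j=\Sigma_j-\Sigma_{j+1}$, this means that
\[
\Big(1+\frac{\log2}{2\ell_j}\Big)\Sigma_j=\Sigma_{j+1}+O(\eta_jb_j).
\]
The factor on the left exceeds one, and the same relation holds for the larger indices.
Therefore $|\Sigma_j|\lesssim\sum_{i\ge j}\eta_ib_i\lesssim\eta_j\ell_jb_j$ by~\eqref{eq:sum}.
Now~\eqref{eq:key} gives $|p_j-c_j|\lesssim\eta_jb_j$, and the induction is complete.

The formula for $a$ follows from~\eqref{eq:claim} and~\eqref{eq:cross}.
If $t_0^+<K$, we repeat Step~1 once on $[t_0^+,K]$, where $|z^+|\simeq1$ and $E(t;\infty)\lesssim\ell_0b_0^2$.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Section~\ref{sec:collapse} proves part~(ii) and the estimate in part~(i).
Proposition~\ref{prop:miss} shows that the lifespan exceeds $K$ for all $s\ne s_*$.
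Since the lifespan is lower semicontinuous, the graph of $s_*$ is closed. As the circle is compact, $s_*$ is continuous.

For part~(iii), fix a small $\sigma>0$ and choose $j$ such that $\rho_{j+1}<\sigma\le\rho_j$ for $s=s_*$.
By~\eqref{eq:line} and~\eqref{eq:T}, $a_{s_*}(T-\sigma)=-c_j\sigma(1+O(\eta_j))$.
At $s=s_*$ we have $|\varsigma_i|<\frac1{10}$ for all $i$, and each of $t_i,c_i,\rho_i$ is continuous in $s$.
Hence $J\to\infty$, $\rho_J\to0$, and $t_J\to T$ as $s\to s_*$.
For $s$ close to $s_*$, the time $T+\sigma$ thus lies in some $I_i^+$ with $|i-j|\le1$.
Proposition~\ref{prop:miss} gives $a_s(T+\sigma)=c_j\sigma(1+O(\eta_j)+o(1))$ as $s\to s_*$.
Finally, $\eta_j\to0$ as $\sigma\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wm}]
The substitution $A\mapsto\bar A$ comes from a reflection of the domain and of the target, so it preserves the wave map equation.
For real $f_0,f_1$ it maps $\mm_s$ to $\mm_{-s}$.
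By uniqueness, $s_*=-s_*$ modulo $2\pi$. Since $s_*$ is small, $s_*=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:illg}]
Fix $K$, a pair in $\mathcal F_K$, and a small $b$.
Pass to~\eqref{eq:main}, move the origin into $\omega$, and rescale so that $|\gamma|\le b$ and $\omega$ contains the disk of radius $2K+1$.
In these variables the energy has $\tau=1$, and the damping coefficient is $\Re\gamma$.
For $t\le K$, the solutions $\mm_s$ are constant near $\partial\omega$. Hence they solve the Neumann problem on $\omega$.
A solution on $\omega$, smooth or weak, gives a solution on the film which is independent of $x_3$.
We take the data of $\mm:=\mm_{s_*}$.

(i) In view of Theorem~\ref{thm:main}(ii), it remains to show that every weak solution $\nn$ with these data equals $\mm$ on $[0,T']$, for each $T'<T$.
Let $\mathcal L_{\nn}=|\nabla\nn|^2-|\partial_t\nn|^2$, and define $\mathcal L_{\mm}$ likewise.
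By density, we may test the weak formulation with $\nn\times\pphi$ for smooth $\pphi$.
This gives $\partial_{tt}\nn-\Delta\nn+\gamma\,\partial_t\nn=\mathcal L_{\nn}\nn$ in the weak Neumann sense. Hence
\[
\frac{\mathrm d}{\mathrm dt}\big(\langle\partial_t\nn,\partial_t\mm\rangle+\langle\nabla\nn,\nabla\mm\rangle\big)
=\int_\Omega(\mathcal L_{\nn}\nn-\gamma\,\partial_t\nn)\cdot\partial_t\mm+(\mathcal L_{\mm}\mm-\gamma\,\partial_t\mm)\cdot\partial_t\nn .
\]
Subtract this from the sum of the two energy inequalities.
Let $\dd=\nn-\mm$, and use $\nn\cdot\partial_t\mm=\dd\cdot\partial_t\mm$ and $\partial_t(\nn\cdot\mm)=-\dd\cdot\partial_t\dd$. We obtain
\[
\J[\dd](t)\le\int_0^t\!\!\int_\Omega\Big(\Im\gamma\,(\partial_t\mm\times\partial_t\dd)\cdot\dd-(\mathcal L_{\nn}-\mathcal L_{\mm})\,\dd\cdot\partial_t\mm+\mathcal L_{\mm}\,\dd\cdot\partial_t\dd\Big).
\]
Since $\mm$ is smooth and $|\dd|\le2$, the integrand is at most $C_{T'}(|\dd|^2+|\nabla_{t,x}\dd|^2)$.
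As $\dd(0)=0$, Gronwall's lemma gives $\dd=0$.

(ii) It suffices to treat $\Omega=\omega$.
A weak solution can be restarted at any time from its current state: the weak formulations fit together by the weak continuity of $\mm\times\partial_t\mm$, and the energy inequalities add up.
Take $s_n\to s_*$ with $s_n\ne s_*$, and extend $\mm_{s_n}$ from $[0,K]$ to a global weak solution in this way.
Along a subsequence, $(\mm_{s_n},\partial_t\mm_{s_n})(t)$ converges weakly in $H^1\times L^2$ for every $t$, by the equicontinuity noted after Definition~\ref{def:weak}.
The limit $\mm^+$ equals $\mm$ on $[0,T)$.
It is a global weak solution, because each nonlinear term is a product of a strongly and a weakly convergent factor, and the energy inequality passes to the limit by lower semicontinuity.

For small $\sigma>0$, Theorem~\ref{thm:main}(iii) shows that $a_{s_n}(T+\sigma)$ stays in a compact subset of $\Cx\setminus\{0\}$.
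So the profile of $\mm^+(T+\sigma)$ is uniformly close to a bubble.
The energy of an equivariant map is at least $2\pi$ times the oscillation of $u_3$. Hence $\J[\mm^+](T+\sigma)\ge3\pi$.

On the other hand, for $t<T$, the energy of $\mm(t)$ in $\{r\ge\delta\}$ is at most $\pi E(t;\infty)+2\pi(1+u_3(t,\delta))$.
Since $\lambda\to0$, this is $O(b^2|\log b|)$ for $t$ close to $T$.
Letting $t\uparrow T$ and then $\delta\downarrow0$, we find $\J[\mm^+](T)<1$.
Restarting at time $T$, we obtain a global weak solution $\mm^-$ whose energy is below $1$ for all $t\ge T$. Thus $\mm^-\ne\mm^+$.

(iii) By~\cite[Theorem~3.7]{ruggeri}, every sequence of approximations with $h,k\to0$ has a subsequence which converges weakly in $H^1(\Omega\times(0,T))$ to a weak solution on $(0,T)$.
By the proof of~(i), the limit is $\mm$. Hence the whole family converges.
If the gradients were bounded in $L^\infty(\Omega\times(0,T))$ along a sequence, then $\nabla\mm$ would be bounded as well. This contradicts~(i).
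\end{proof}

\end{document}
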